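\documentclass[10pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathbb W}
\newcommand{\E}{\mathbb E}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathbf P}
\newcommand{\M}{\mathbf M}
\newcommand{\uu}{\mathbf U}
\newcommand{\mon}{\mathbf H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
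\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\HL}{\mathrm{HL}(S,\V^\otimes)}
\newcommand{\typ}{\mathrm{typ}}
\newcommand{\mtyp}{\mathrm{mtyp}}
\newcommand{\trans}{\mathrm{trans}}
\newcommand{\cm}{c^{\mathrm{mot}}}
\DeclareMathOperator{\gr}{Gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\trdeg}{trdeg}

\title{On the density of typical Hodge loci beyond Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\V$ be the variation of mixed Hodge structures on the cohomology of a family of complex varieties. The Zilber--Pink conjecture predicts that its typical Hodge locus is empty or Zariski-dense. The difficulty lies in isolated special points, which have so far been handled only on Shimura varieties. We prove the prediction, with motivic Galois groups in place of Mumford--Tate groups, when $\gr(\V)$ is of abelian type or has level at least $3$, and for Noether--Lefschetz loci with large monodromy satisfying Green's criterion. For instance, in a sufficiently ample linear system on any Calabi--Yau threefold $Y$, the surfaces of Picard number exactly $\rho(Y)+1$ are Zariski-dense. For arbitrary smooth projective families, we show that the prediction itself follows from the Hodge conjecture and its $p$-adic variational form.

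The proofs rest on a specialization theorem for $p$-adic periods at roots of unity. We also determine the euclidean closure of the transverse Hodge locus of any admissible variation, which answers a question of Khelifa.
\end{abstract}

\tableofcontents

\section{Introduction}

Consider a smooth irreducible quasi-projective complex variety $S$ carrying an integral variation of mixed Hodge structures $\V$, admissible and graded-polarized. Write $(\pp,D_\pp)$ for its generic Hodge datum and $\Phi$ for its period map. The Hodge locus $\HL$ is the union of the special subvarieties, that is, of the irreducible components $Z$ of the preimages under $\Phi$ of the strict Mumford--Tate subdomains $D_\M\subset D_\pp$.

Such a $Z$ is \emph{transverse} if $\Phi(Z)$ meets the smooth locus of $\Phi(S)$ and its codimension in $\Phi(S)$ is that of $D_\M$ in $D_\pp$. It is \emph{typical} if this holds with $\M$ the generic Mumford--Tate group of $Z$. This paper is about the density half of the Zilber--Pink program of \cite{Kl,BKU}.

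\begin{conjecture}[{\cite[Conj.~1.2(b)]{Kh}, after \cite[Conj.~2.7]{BKU}}]\label{conj}
If $\HL_\typ$ is non-empty, it is Zariski-dense in $S$.
\end{conjecture}

Extending the work of \cite{BKU,ES,KU} on pure variations, Khelifa settled the transverse analogue.

\begin{theorem}[{\cite[Thm.~1.8]{Kh}}]\label{khelifa}
If $\HL_\trans$ is non-empty, it is Zariski-dense in $S$.
\end{theorem}

To pass from Theorem \ref{khelifa} to Conjecture \ref{conj}, one must show that many transverse subvarieties carry no unexpected Hodge tensor. In factorwise positive dimension, monodromy arguments do this \cite[Cor.~1.6]{Kh}. They say nothing about isolated points.

For points, the results we know of concern Shimura varieties. Baldi, Binyamini, Daw and Urbanik \cite[Thm.~1.4]{BBDU} prove euclidean density in Shimura varieties of abelian type with simple adjoint group, using Masser--W\"ustholz estimates and heights of Hecke correspondences. A proof of the Zilber--Pink conjecture for mixed Shimura varieties has also been announced \cite{OAI}; we do not use it. Hecke correspondences and isogeny estimates are not available for a general period map.

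\subsection*{The motivically typical locus}

We call $\V$ \emph{geometric} if $\V_s$ is a sum of groups $H^i(X_s-D'_s,D''_s-D'_s)$, where $X\to S$ is smooth and projective and $D'+D''$ is a relative simple normal crossing divisor. Three Lie algebras then act on $\V_s$:
\begin{itemize}
\item $\fh_s$, that of the algebraic monodromy group;
\item $\fp_s$, that of the Mumford--Tate group of the fibre;
\item $\fg_s\supset\fp_s$, that of its motivic Galois group in the sense of Nori \cite{HM}.
\end{itemize}
They are mixed Hodge substructures of $\End(\V_s)$. One expects that $\fg_s=\fp_s$, and for smooth projective fibres this follows from the Hodge conjecture.

For a mixed Hodge structure $V$, put $\delta(V)=\dim V_\C/F^0V_\C$. Set
\[
c(s)=\delta(\fh_s/\fh_s\cap\fp_s),\qquad \cm(s)=\delta(\fh_s/\fh_s\cap\fg_s).
\]
The integer $c(s)$ is the codimension in $D_\pp$ of the Mumford--Tate domain of $\V_s$. So a special subvariety $Z$ whose image meets the smooth locus of $\Phi(S)$ is typical exactly when $c(z)\le\dim\Phi(S)-\dim\Phi(Z)$ for some $z\in Z$.

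\begin{definition}
Such a $Z$ is \emph{motivically typical} if $\cm(z)\le\dim\Phi(S)-\dim\Phi(Z)$ for some $z\in Z$. The union of these subvarieties is denoted $\HL_\mtyp$.
\end{definition}

Thus $\HL_\mtyp=\HL_\typ$ if $\fg_s=\fp_s$ for all $s$. Related Galois-theoretic and motivic loci are studied in \cite{Kr,Te}.

A variation is \emph{of abelian type} if it lies in the tannakian category generated by the $H^1$ of an abelian scheme. We also need the classical setting of Noether--Lefschetz theory.

\begin{definition}\label{green}
Let $Y$ be a smooth projective variety and $X\subset S\times Y$ a smooth family of subvarieties such that $H^2(Y,\Q)\to H^2(X_s,\Q)$ is injective. Let $\E_s\subset H^2(X_s,\Q(1))$ be the orthogonal complement of the image, for the form defined by an ample class on $Y$. We call $X$ a \emph{Green family} if:
\begin{itemize}
\item $\E^{-1,1}\neq0$ and the algebraic monodromy group of $\E$ is $\mathbf{SO}(\E_s)$;
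\item for some $s$ and some $\lambda\in\E_s^{0,0}$, the map $T_sS\to\E_s^{-1,1}$, $u\mapsto\overline\nabla_u\lambda$, is onto.
\end{itemize}
\end{definition}

Our main result is unconditional.

\begin{theorem}\label{main}
Let $\V$ be geometric, with $\HL_\trans$ non-empty. Then $\HL_\mtyp$ is Zariski-dense in $S$ in each of the following cases:
\begin{itemize}
\item[(1)] the transverse Hodge locus of $\gr(\V)$ is empty;
\item[(2)] the tannakian category generated by $\V$ contains a variation of abelian type whose transverse Hodge locus is non-empty;
\item[(3)] one of the summands of $\V$ is the $H^2$ of a Green family.
\end{itemize}
\end{theorem}

Cases (1) and (2) cover every $\V$ such that $\gr(\V)$ is of abelian type or has finite monodromy. By \cite[Thm.~3.3]{BKU}, as stated in \cite[Thm.~1.18]{Kh}, they also cover every $\V$ such that $\gr(\V)$ has level at least $3$.

\subsection*{Noether--Lefschetz points}

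Hodge classes of degree two are algebraic, so case (3) has a purely Hodge-theoretic consequence.

\begin{theorem}\label{picard}
In a Green family, the points $s$ with $\rho(X_s)=\rho(Y)+1$ are Zariski-dense in $S$.
\end{theorem}

The new case is $\dim S=\dim\E_s^{-1,1}\ge2$. There the general Noether--Lefschetz components are points and the period domain is not hermitian. Surfaces in a Calabi--Yau threefold always have this number of parameters.

\begin{corollary}\label{cy}
Let $Y$ be a smooth projective threefold with $K_Y\cong\OO_Y$ and $H^2(Y,\OO_Y)=0$, and let $L$ be very ample. For $n$ large, the smooth surfaces of Picard number exactly $\rho(Y)+1$ are Zariski-dense in $|nL|$.
\end{corollary}

\subsection*{The general case}

The only known route to Conjecture \ref{conj} in general went through the finiteness of the atypical locus \cite[Cor.~1.5]{Kh}. We show that classical conjectures on algebraic cycles suffice.

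The \emph{$p$-adic variational Hodge conjecture} of Fontaine and Messing (see \cite[\S9]{MP}) concerns a smooth projective scheme over a complete discrete valuation ring of mixed characteristic with perfect residue field. It predicts that if the crystalline class of a rational cycle of codimension $a$ on the special fibre lies in $F^a$, then it is the class of a rational cycle on the generic fibre.

\begin{theorem}\label{conditional}
Assume the Hodge conjecture and the $p$-adic variational Hodge conjecture.
\begin{itemize}
\item[(i)] For every geometric $\V$ with $\HL_\trans\ne\emptyset$, the locus $\HL_\mtyp$ is Zariski-dense.
\item[(ii)] Conjecture \ref{conj} holds for every variation in the tannakian category generated by the cohomology of a smooth projective family.
\end{itemize}
\end{theorem}

We do not prove Conjecture \ref{conj} unconditionally. Our method sees motivic tensors rather than Hodge tensors. It does not apply to variations which are not known to be geometric, and it gives Zariski density only.

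\subsection*{Euclidean density}

For mixed variations, euclidean density can fail even for the transverse locus. The following complement to \cite{Kh} describes the failure for any admissible $\V$.

\begin{proposition}\label{euclid}
After a finite \'etale base change, the euclidean closure of $\HL_\trans$ is empty, or all of $S$, or the real hypersurface $\{|f|=1\}$ for a non-constant unit $f\in\OO(S)^\times$. The last case occurs with $h^{-1,-1}_{\Lie(\pp)}=2$, so \cite[Question~1.15]{Kh} has a negative answer.
\end{proposition}

\subsection*{Method and related work}

Starting from one transverse point $s$, we construct an integral $p$-adic arc $\iota(T)$ through $s$ such that $\iota(\zeta-1)$ is special for every root of unity $\zeta$ of $p$-power order. These points are analogues of quasi-canonical liftings in Serre--Tate theory.

We then prove that, along \emph{any} Zariski-dense integral arc, almost all the points $\iota(\zeta-1)$ satisfy $\cm\le\dim S$ (Theorem \ref{special}). The reason is that periods have logarithmic growth, and a quotient of such functions which is invariant under $\mu_{p^\infty}$ is a rational function of $\log(1+T)$. Specializing at roots of unity therefore costs one transcendence degree, which is exactly what the Ax--Schanuel theorem can spare.

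Several ingredients are borrowed. Lawrence and Venkatesh \cite{LV} applied Ax--Schanuel to $p$-adic period maps. Maulik and Poonen \cite{MP} used the Berthelot--Ogus theorem to study jumps of the Picard number. Comparing Galois conjugates which differ by bounded torsion is an idea of Boxall \cite{Box}, and our choice of primes follows Ogus \cite{Og}. Lemma \ref{integral} is a variant of the Dieudonn\'e--Dwork lemma, in the spirit of the integrality of mirror maps \cite{Vol}. When the transverse locus is the preimage of the roots of unity under a unit, Theorem \ref{main} is close to the cyclotomic Hilbert irreducibility theorem of Dvornicich and Zannier \cite{DZ}.

\subsection*{Organization of the paper}

Sect.~\ref{s2} reduces the problem to isolated points. Sect.~\ref{s3} proves the specialization theorem. The arcs are constructed in Sect.~\ref{s4} for normal functions and in Sect.~\ref{s5} for pure classes. The density theorems are deduced in Sect.~\ref{s6}, and Proposition \ref{euclid} is proved in Sect.~\ref{s7}.

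\subsection*{Conventions and notations}
\begin{itemize}
\item Hodge structures have rational coefficients. A Hodge class is a rational vector of $W_0\cap F^0$.
\item The function $\delta$ is additive in exact sequences, by strictness.
\item $\langle\V\rangle$ is the tannakian category generated by $\V$, and $\mon$ is the algebraic monodromy group.
\end{itemize}

\section{Transverse Hodge classes}\label{s2}

Our statements may be checked on a finite \'etale cover. We therefore assume that the monodromy of each variation under consideration lies in a neat arithmetic subgroup of its generic Mumford--Tate group and has connected Zariski closure. The objects of $\langle\V\rangle$ then correspond to the representations of $\pp$.

By the theorem of the fixed part \cite{An}, $\mon$ is normal in $\pp$ and representations of $\pp/\mon$ give constant variations. Hence $\fp:=\Lie\pp$ equals $\fh_s+\fp_s$ for every $s$. In particular $c(s)=\delta(\fp/\fp_s)$, as claimed in the introduction.

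To prove that a locus is Zariski-dense, it suffices to find one of its points in each small enough dense open subset. So we may shrink $S$ at will, and we assume that the period maps under consideration are submersions onto smooth images. Codimensions of special subvarieties can then be computed in $S$.

\subsection{Two kinds of classes}

Let $\E$ be a variation and $\lambda\in F^0\E_{s,\C}$. Extend $\lambda$ to a local section $\tilde\lambda$ of $F^0$, and define
\[
\kappa_\lambda:T_sS\to F^{-1}\E_{s,\C}/F^0,\qquad u\mapsto\nabla_u\tilde\lambda.
\]
If $\lambda$ is a Hodge class, then $Q=\fh_s\lambda=\fp\lambda$ is a mixed Hodge substructure of $\E_s$, and $\kappa_\lambda$ takes values in $Q_\C/F^0$.

\begin{definition}
The Hodge class $\lambda$ is \emph{transverse} if $r=\delta(Q)$ is positive and $\kappa_\lambda$ maps onto $Q_\C/F^0$.
\end{definition}

In that case $Q_\C=F^{-1}Q_\C$. Moreover, the locus where $\lambda$ stays Hodge is smooth of codimension $r$ at $s$, and is a branch of a transverse special subvariety.

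\begin{lemma}\label{kinds}
Let $\W\in\langle\V\rangle$ have non-empty transverse Hodge locus. Every dense open subset of $S$ contains a point $s$ with a transverse class $\lambda\in\E_s$, where $\E\in\langle\W\rangle$ is of one of two kinds:
\begin{itemize}
\item[(N)] $\E$ is an extension of $\Q(0)$ by $H_1(A/S)$, where $A$ is an abelian scheme or $\Gm$; the class $\lambda$ splits $\E_s$, and $Q=H_1(A_s)$;
\item[(P)] $\E\in\langle\gr(\W)\rangle$ is pure of weight $0$.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof $\pp$ and $\Phi$ refer to $\W$. By Theorem \ref{khelifa} we may replace $S$ by the open subset. Let $Z$ be transverse for $D_\M$, of codimension $m$. Let $\Omega$ be a small $m$-dimensional disc meeting $Z$ transversally at a general point $z$, and let $\tilde\Phi$ be a local lift of $\Phi$ which maps $Z$ into $D_\M$.

Near $(z,1)$, the set
\[
\{(y,g)\in\Omega\times\pp(\C):g^{-1}\tilde\Phi(y)\in D_\M\}
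\]
is a manifold of dimension $\dim\pp$. Its projection to $\pp(\C)$ has $(z,1)$ as an isolated point of a fibre, so it is locally finite and open. The critical values form a proper analytic subset near $1$. This subset cannot contain all nearby points of $\pp(\Q)$, because these are dense in $\pp(\R)$. After a rational conjugation of $\M$, we thus get a point $s$ with $\tilde\Phi(s)\in D_\M$ such that $T_sS\to(\fp/\fm)_\C/F^0$ is onto.

Any rational vector $\lambda$ fixed by $\M$ but not by $\pp$ is now a transverse class. Indeed $Q$ is a quotient of $\fp/\fm$. If $\delta(Q)$ were zero, $\lambda$ would be Hodge on an open subset of $D_\pp$, hence fixed by $\pp$.

Let $\uu$ be the unipotent radical of $\pp$. If $\M\uu\neq\pp$, the image of $\M$ is a strict reductive subgroup of $\pp/\uu$. It is the fixer of a vector in some representation, and this gives (P).

Suppose $\M\uu=\pp$. Since $\fu$ is nilpotent, $(\fm\cap\fu)+[\fu,\fu]$ is a strict $\pp$-stable subspace of $\fu$. Let $Q$ be a simple $\pp/\uu$-module quotient of $\fu$ which kills it. Then $\pp$ maps onto $Q\rtimes(\pp/\uu)$, and $\M$ maps onto the second factor. Take for $\E$ the affine representation $Q\oplus\Q\lambda$.

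The Hodge structure $Q$ is pure of negative weight and $Q_\C=F^{-1}Q_\C$. So it has type $\{(-1,0),(0,-1)\}$ or type $(-1,-1)$. In the first case the corresponding variation is the homology of an abelian scheme. In the second $\pp$ acts by scalars, so $Q=\Q(1)$. This gives (N).
\end{proof}

\subsection{Reduction to isolated points}

Let $\lambda\in\E_s$ be transverse, with $\E\in\langle\V\rangle$. A general linear section $S'\subset S$ of dimension $r$ is smooth and irreducible, and $\pi_1(S')\to\pi_1(S)$ is onto. Meeting the Hodge locus of $\lambda$ transversally near $s$ is a non-empty open condition on $S'$ for the euclidean topology. So, after moving $s$ within that locus, we may assume that $s\in S'$ and that $\lambda$ is transverse on $S'$. The function $\cm$ is the same on $S'$ as on $S$.

Call a point $x\in S'$ \emph{good} if $\cm(x)\le r$ and $x$ is isolated in the locus in $S'$ of some Hodge class of $\E_x$. The locus of that class in $S$ has codimension at least $r$ at $x$. Hence a good point lies on a motivically typical subvariety of $S$. It therefore suffices to find one good point in the following situation.

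\begin{setting}\label{setting}
$\V$ is geometric, $\E\in\langle\V\rangle$, and $\lambda\in\E_s$ is a transverse class with $r=\dim S$. Thus $\kappa_\lambda:T_sS\to Q_\C/F^0$ is bijective.
\end{setting}

\section{Periods at roots of unity}\label{s3}

\subsection{Residue discs}\label{discs}

Let $\V$ be geometric, $s\in S$ and $r=\dim S$. Let $\check D=\mon(\C)F_s^\bullet$ be the orbit of the Hodge filtration in the flag variety of $\V_{s,\C}$.

Choose a smooth finitely generated $\Z$-algebra $B\subset\C$ over which $S$, $s$, the family and $\check D$ are defined, with good reduction and locally free Hodge cohomology. We will enlarge $B$ so that the same holds for finitely many further objects, and so that finitely many given non-zero elements become units.

Let $b$ be an $\mathbb F_p$-point of $\operatorname{Spec}B$. Put $\OO=W(\overline{\mathbb F}_p)$ and $K=\OO[1/p]$, with Frobenius $\sigma$. By smoothness, $b$ lifts to an injection $B\to\Z_p$. Extend it to an isomorphism of fields $\C\cong\overline K$, and identify these two fields.

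Take local coordinates $t_1,\dots,t_r$ over $\OO$ which vanish at $s$. The residue disc
\[
\mathcal D=\{t\in\overline K^r:|t|<1\}
\]
is then a subset of $S(\C)$. Let $V_K$ be the de Rham cohomology of the fibre at $s$. Let $\Pi(t)\in\mathrm{GL}_n(K[[t]])$ be the parallel transport from $s$ for the Gauss--Manin connection, written in an integral basis adapted to the Hodge filtration. Put $\Psi(t)=\Pi(t)^{-1}F_t^\bullet$.

We use two standard facts from $p$-adic Hodge theory (\cite{BO}, \cite[\S\S V--VI]{Fa}, \cite{Be}).
\begin{itemize}
\item[(F1)] The Gauss--Manin connection is convergent. Its horizontal sections converge on every open residue disc, generic ones included.
\item[(F2)] For $x\in\mathcal D$, the $p$-adic \'etale cohomology of the fibre at $x$ is crystalline, and $\Pi(x)V_K$ is its $D_{\mathrm{cris}}$ inside de Rham cohomology.
\end{itemize}

\begin{lemma}\label{rational}
Let $x\in\mathcal D$, and identify $\V_{x,\C}$ with $V_K\otimes_K\overline K$ by means of $\Pi(x)$.
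\begin{itemize}
\item[(i)] This identification respects the monodromy groups and all subvariations of tensor constructions, and $\Psi(x)\in\check D$.
\item[(ii)] The connected motivic Galois group of the fibre at $x$ becomes a subgroup $G_x$ of $\mathrm{GL}(V_K)$ defined over $K$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The connection has regular singularities, so the Zariski closure of the graph of complex parallel transport is an $\mon_\C$-torsor over $S$. The series $\Pi(t)$ is the Taylor expansion of this transport. It therefore satisfies the equations of the torsor, and so does $\Pi(x)$. Thus $\Pi(x)$ is a topological parallel transport composed with an element of $\mon(\C)$. The claims follow, since the complex period map takes values in $\check D$.

(ii) The motivic Galois group is the stabilizer of all submotives of tensor constructions on the fibre. Such a submotive $N$ is defined over a finite extension $L$ of $K$, and its \'etale realization $N_p$ is crystalline. The comparison isomorphism is functorial on Nori motives \cite{Be,DN}, and $L/K$ is totally ramified. Hence $N_{\mathrm{dR}}=D_{\mathrm{cris}}(N_p)\otimes_KL$. By (F2), this subspace is defined over $K$.
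\end{proof}

An \emph{integral arc} is an element $\iota\in(T\OO[[T]])^r$. We view it both as a formal arc in the complex variety $S$ and as an analytic map from the open unit disc to $\mathcal D$. We use the coordinate $z=1+T$, and put $x_\zeta=\iota(\zeta-1)$ for $\zeta\in\mu_{p^\infty}$.

\begin{theorem}\label{special}
Let $\iota$ be an integral arc which is Zariski-dense in $S$. Then $\cm(x_\zeta)\le\dim S$ for all but finitely many $\zeta\in\mu_{p^\infty}$.
\end{theorem}

\subsection{Functional transcendence}

Let $\gamma$ be a non-constant formal arc in $S$ centred at $s$, with Zariski closure $\Sigma$. It lifts to a resolution of $\Sigma$. For any admissible variation on $S$, the monodromy of this resolution gives a subalgebra $\fh_\gamma\subset\fh_s$, which is a mixed Hodge substructure. The arc $\Psi\circ\gamma$ lies in the corresponding orbit $\check D_\gamma$ of $F^\bullet_s$.

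\begin{lemma}\label{as}
One has $\trdeg_\C\C(\Psi\circ\gamma)\ge\dim\check D_\gamma+1-\dim\Sigma$.
\end{lemma}

\begin{proof}
We may assume that $\Sigma$ is smooth. Let $\Gamma\subset\Sigma\times\check D_\gamma$ be the Zariski closure of $(\gamma,\Psi\circ\gamma)$. Some analytic component $U$ of the intersection of $\Gamma$ with the graph of the period map contains this formal arc. So $\dim U\ge1$, and the projection of $U$ to $\Sigma$ is Zariski-dense.

By the Ax--Schanuel theorem \cite{Chi,GK}, a component whose projection lies in no strict weakly special subvariety satisfies $\dim\Gamma\ge\dim\check D_\gamma+\dim U$. It remains to subtract $\dim\Sigma$.
\end{proof}

Let $C$ be the completion of $\overline K$. Call an analytic function $f\in C[[T]]$ on the open unit disc \emph{tempered} if its Gauss norms satisfy $|f|_\rho=O((1-\rho)^{-N})$ for some $N$, as $\rho\to1$. Let $\mathcal M$ be the fraction field of the ring of tempered functions. An element $\epsilon\in\mu_{p^\infty}$ acts on $\mathcal M$ by $z\mapsto\epsilon z$.

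\begin{lemma}\label{fixed}
The fixed field of $\mu_{p^\infty}$ in $\mathcal M$ is $C(\log z)$.
\end{lemma}

\begin{proof}
For every $j$ we have $|\log z|_\rho\ge p^j\rho^{p^j}$. Taking $p^j$ close to $(1-\rho)^{-1}$ gives $|\log z|_\rho\gg(1-\rho)^{-1}$. The Gauss norms are multiplicative and non-decreasing in $\rho$. So a non-zero function with $|f|_\rho=O((1-\rho)^{-N})$ cannot be divisible by a product of more than $N$ functions of the form $\log z-a$.

Let $f/g\neq0$ be invariant. Its divisor is invariant, and each orbit of $\mu_{p^\infty}$ is the divisor of some $\log z-a$. By the first paragraph, only finitely many orbits occur. Hence $f/g=R(\log z)\,u$, where $R$ is rational and $u$ is invariant, without zeros or poles.

Such a $u$ is bounded, and $u-u(1)$ is divisible by $\log z$. The case $N=0$ above shows that $u$ is constant.
\end{proof}

Along an integral arc, write $\Pi(z)$ for $\Pi(\iota(T))$. Call a series \emph{bounded} if it lies in $\OO_L[[T]][1/p]$ for a finite extension $L/K$. By Weierstrass preparation, a non-zero bounded series has finitely many zeros in the open unit disc.

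\begin{lemma}\label{growth}
The entries of $\Pi(z)^{\pm1}$ are tempered. For $\epsilon\in\mu_{p^\infty}$, the entries of $\Pi(z)\Pi(\epsilon z)^{-1}$ are bounded.
\end{lemma}

\begin{proof}
Write $(d/dz)^m\Pi=A_m\Pi$, with $A_m$ bounded. By (F1) this system is solvable in the generic unit disc. For such a system of rank $n$, the theorem of Dwork and Robba \cite{DR} gives $\|A_m/m!\|=O(m^{n-1})$ for the Gauss norm of radius one.

Evaluating at $T=0$ shows that $\Pi$ is tempered. The dual system gives the same for $\Pi^{-1}$. Finally, Taylor's formula reads
\[
\Pi(z)\Pi(\epsilon z)^{-1}=\sum_{m\ge0}(1-\epsilon)^mz^m\,\frac{A_m(\epsilon z)}{m!},
\]
and this sum converges for the Gauss norm.
\end{proof}

\subsection{Proof of Theorem \ref{special}}

Embed the flag variety in a projective space by Pl\"ucker coordinates.

\begin{lemma}\label{degree}
There is a constant $C_0$ with the following property. For every $x\in\mathcal D$, the $\Gal(\overline K/K)$-conjugates of $\Psi(x)$ lie in a closed subvariety of dimension at most $\dim\check D-\cm(x)$, the degrees of whose components have sum at most $C_0$.
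\end{lemma}

\begin{proof}
Let $O=G_x\Psi(x)$. Since $G_x$ contains the Mumford--Tate group, Deligne's splitting provides a cocharacter $\mu$ of $G_x$ which splits $\Psi(x)$. Let $\fg^{<0}\subset\Lie G_x$ be the sum of the weight spaces of $\mu$ complementary to $F^0$. Then $\exp(\fg^{<0})\Psi(x)$ is dense in $O$. This set is the image of a linear space under a polynomial map of bounded degree. So $\deg\overline O$ is bounded in terms of $n$.

By Lemma \ref{rational}(ii), the Galois conjugates of $\mu$ are again cocharacters of $G_x$, with the same weights on $V_K$. A maximal torus contains at most $n!$ such cocharacters. Hence $O$ has at most $n!$ Galois conjugates.

Let $Z$ be a component through $\Psi(x)$ of the intersection of $\overline O$ with the closure of $\check D$. By Lemma \ref{rational}(i), the tangent spaces of the two orbits at $\Psi(x)$ meet in dimension
\[
\delta(\fg_x)+\delta(\fh_x)-\delta(\fg_x+\fh_x)=\delta(\fg_x\cap\fh_x)=\dim\check D-\cm(x).
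\]
This bounds $\dim Z$. Since $\check D$ is defined over $K$, B\'ezout's theorem bounds the sum of the degrees of the conjugates of $Z$. Their union is the required subvariety.
\end{proof}

\begin{proof}[Proof of Theorem \ref{special}]
Put $d=\dim\check D-r$. We may assume that $d\ge1$. Fix $k$ so large that
\begin{equation}\label{choice}
h:=\binom{k+d}{d}>C_0\binom{k+d-1}{d-1}.
\end{equation}
Let $\omega$ be the Pl\"ucker vector of the Hodge filtration, which is constant in our basis. Then $\phi(z)=\Pi(z)^{-1}\omega$ is a Pl\"ucker vector of $\Psi\circ\iota$. It has coefficients in $K$, and it is tempered by Lemma \ref{growth}.

By Lemma \ref{as}, the ratios of the coordinates of $\phi$ generate a field of transcendence degree at least $d+1$ over $\C$. The same holds over $C$, since these series have coefficients in $K$. So $d$ of the ratios are algebraically independent over $C(\log z)$. It follows that $h$ of the coordinates of $f=\phi^{\otimes k}$ are linearly independent over $C(\log z)$.

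By Lemma \ref{fixed} and Artin's lemma on fixed fields, there are $\epsilon_1,\dots,\epsilon_h\in\mu_{p^\infty}$ such that
\[
f(\epsilon_1z)\wedge\dots\wedge f(\epsilon_hz)\neq0.
\]
Apply $\Pi(z)$ to this tensor. By Lemma \ref{growth} the result is bounded, so it vanishes at only finitely many $z$.

Therefore, for $\zeta$ of large enough order, the $h$ points $\Psi(x_{\epsilon_i\zeta})$ impose independent conditions on forms of degree $k$. For such $\zeta$, each $\epsilon_i\zeta$ has the same order as $\zeta$, so is conjugate to $\zeta$ over $K$. These $h$ points are thus Galois conjugates of $\Psi(x_\zeta)$.

An irreducible projective variety $Z$ of dimension $e$ imposes at most $\deg(Z)\binom{k+e}{e}$ conditions on forms of degree $k$ \cite{Cha}. If $\cm(x_\zeta)>r$, Lemma \ref{degree} gives $h\le C_0\binom{k+d-1}{d-1}$. This contradicts \eqref{choice}.
\end{proof}

\section{Special arcs}\label{s4}

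\subsection{Zariski closure of a special arc}

We work in Setting \ref{setting}. Formal parallel transport for $\E$ is again denoted by $\Pi$.

\begin{definition}\label{arc}
An integral arc $\iota$ is \emph{special, with direction $e\in Q_\C-F^0$}, if:
\begin{itemize}
\item[(a)] there is a polynomial $\Lambda(\tau)=\lambda+\tau e+\cdots$ in $\E_{s,\C}[\tau]$ such that $\Pi(\iota(T))\Lambda(\log z)\in F^0$ as a formal series;
\item[(b)] each $x_\zeta$ is isolated in the locus of a Hodge class of $\E_{x_\zeta}$.
\end{itemize}
\end{definition}

By Theorem \ref{special}, a Zariski-dense special arc contains good points. The next lemma controls the Zariski closure $\Sigma$ of $\iota$. We take $\fh_\iota$ relative to $\E$, and put $Q_\iota=\fh_\iota\lambda$.

\begin{lemma}\label{closure}
If $\iota$ satisfies \textup{(a)}, then $e\in Q_{\iota,\C}+F^0$ and $\dim\Sigma\ge\delta(Q_\iota)$.
\end{lemma}

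\begin{proof}
Differentiating (a) at $T=0$ gives $\kappa_\lambda(\iota'(0))=e$ modulo $F^0$. So $\iota$ is non-constant, and the first claim holds.

Consider the variety $\{(\tau,F)\in\mathbb A^1\times\check D_\iota:\Lambda(\tau)\in F^0\}$. Its tangent space at $(0,F_s^\bullet)$ has dimension at most $1+\dim\check D_\iota-\delta(Q_\iota)$. It contains the formal arc $(\log z,\Psi\circ\iota)$, so this number bounds $\trdeg_\C\C(\Psi\circ\iota)$. Now apply Lemma \ref{as}.
\end{proof}

In both cases of Lemma \ref{kinds}, $Q$ is pure and polarizable. Fix a decomposition $Q=\bigoplus Q_i$ into simple Hodge structures.

Call $e\in Q_\C$ \emph{general} if $e\notin Q'_\C+F^0$ for every Hodge substructure $Q'\subset Q$ with $\delta(Q')<r$. By Lemma \ref{closure}, a special arc with general direction is Zariski-dense.

\begin{lemma}\label{general}
Let $L\subset Q_\C$ be a finitely generated $\Z_p$-module. Assume that $L$ meets $Q_{i,\C}-F^0$ for every $i$ with $\delta(Q_i)>0$. Then $L$ contains a general vector.
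\end{lemma}

\begin{proof}
Suppose $\delta(Q')<r$. Then some $Q_i$ with $\delta(Q_i)>0$ maps non-trivially, hence injectively, to $Q/Q'$. By strictness, $L\not\subset Q'_\C+F^0$. So $L\cap(Q'_\C+F^0)$ has smaller rank than $L$. There are only countably many $Q'$, and we conclude by Baire's theorem.
\end{proof}

\subsection{Normal functions}

\begin{proposition}\label{normal}
In Setting \ref{setting}, if $\E$ is of kind \textup{(N)}, there is a good point.
\end{proposition}

\begin{proof}
A multiple of the class of $\E$ is an admissible normal function with values in $A$, that is, an algebraic section $\nu$ of $A\to S$. We may assume that $\nu(s)=0$. Transversality says that $d\nu:T_sS\to\Lie A_s$ is bijective. We enlarge $B$ so that this remains true over $B$.

\emph{Step 1: choice of the prime.} If $A$ is abelian, the $Q_i$ correspond to abelian subvarieties $A_i\subset A_s$, which we spread out over $B$. Specialize $B$ to a number field. By Chebotarev's theorem, there are infinitely many primes of degree one at which all the Frobenius traces $a_i$ on $H^1(A_i)$ are non-zero. Since $|a_i|\le2\dim(A_i)\sqrt p$, these integers are prime to $p$ when $p$ is large.

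Let $b$ be given by such a prime. Then every $A_i$ has positive $p$-rank at $b$. If $A=\Gm$, any $b$ will do.

\emph{Step 2: the arc.} Let $\widehat A$ be the formal group of $A$ over $\OO[[t]]$. By rigidity of groups of multiplicative type, each homomorphism from $\widehat{\mathbb G}_m$ to the closed fibre of $\widehat A$ lifts uniquely to a homomorphism $j:\widehat{\mathbb G}_m\to\widehat A$ over $\OO[[t]]$.

The induced map of Dieudonn\'e crystals is horizontal. So $dj(z\partial_z)\in\Lie A$ is the class modulo $F^0$ of a horizontal section $\Pi(t)e_j$, with $e_j\in Q_K$. The vectors $e_j$ form a finitely generated $\Z_p$-module, to which Lemma \ref{general} applies by Step 1. Choose $j$ such that $e_j$ is general.

We have $j(t,1)=0$, and $d\nu(0)$ is invertible over $\OO$. So the equation
\[
\nu(t)=j(t,z)
\]
has a unique solution $t=\iota(T)$ in $(T\OO[[T]])^r$.

\emph{Step 3: the arc is special.} Near $s$, the class of $\Pi(t)\lambda$ modulo $F^0$ is a fixed non-zero rational multiple of $\log_A\nu(t)$. Along $\iota$ we have $\log_A\nu=\log z\cdot dj(z\partial_z)$. This proves (a), with $\Lambda$ linear and direction a non-zero multiple of $e_j$.

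If $\zeta^{p^m}=1$, then $p^m\nu=p^m(\nu-j(\cdot,\zeta))$ on $\mathcal D$. The section $\nu-j(\cdot,\zeta)$ vanishes at $x_\zeta$, and its jacobian there is congruent to $d\nu(0)$ modulo the maximal ideal. So $x_\zeta$ is an isolated zero of $p^m\nu$, which proves (b).

Thus $\iota$ is a special arc with general direction, and it contains good points.
\end{proof}

\section{Special arcs for pure classes}\label{s5}

Assume now that $\E$ is of kind (P). Then $\E$ is a direct factor of $\bigoplus_aR^{2a}g_*\Q(a)$ for some smooth projective morphism $g$ to $S$. For instance, one can take a disjoint union of fibre products of strata of the family defining $\V$.

In this section $\fh$, $\check D$, $\Pi$ and $\Psi$ refer to the cohomology of $g$. This does not change $Q$. We invert in $B$ all primes up to $2\dim(g)+1$. We write $\varphi$ for the crystalline Frobenius at $s$, Tate twists included.

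\subsection{An integrality lemma}

In the next lemma, $g$ is any smooth projective family spread out as in Sect.~\ref{discs}, over a base of any dimension $m$. We write $E$ for the de Rham lattice of $\bigoplus_aR^{2a}g_*\Q(a)$ at the origin. For a series $f$ over $K$, we put $f^*(T)=f^\sigma((1+T)^p-1)$.

\begin{lemma}\label{integral}
Let $\Lambda\in E_K[[T]]$ be integral modulo $T^2$ and satisfy
\[
(\varphi\Lambda)\big((1+T)^p-1\big)=\Lambda(T),
\]
where $\varphi$ acts on the coefficients. Let $t\in(TK[[T]])^m$ be such that $w=\Pi(t)\Lambda$ lies in $F^0$. If $\kappa_{\Lambda(0)}$ is injective modulo $p$, then $t$ and $w$ have integral coefficients.
\end{lemma}

\begin{proof}
Write $\nabla=d+N$, and let $N_\alpha$ be the matrix of $\nabla_{\partial_t}^\alpha$ on the basis. It is integral, and it maps $F^0$ into $F^{-|\alpha|}$.

Let $J(t)$ be the matrix of Frobenius for the lift $t_i\mapsto t_i^p$. By Mazur's divisibility \cite{Ma}, $p^iJ(t)$ is integral on $F^{-i}$. Horizontality gives $J(t)\Pi^\sigma(t^p)=\Pi(t)J(0)$. The assumption on $\Lambda$ reads $J(0)\Lambda^*=\Lambda$.

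For any $y\in(TK[[T]])^m$ and any series $v$ with values in $F^0$, put
\begin{align*}
\Theta(y,v)&=\Pi(y)J(0)\big(\Pi(y)^{-1}v\big)^*
=J(y)\,\Pi^\sigma(y^p)\,\Pi^\sigma(y^*)^{-1}v^*\\
&=\sum_\alpha\frac{(y^*-y^p)^\alpha}{\alpha!}\,J(y)N_\alpha^\sigma(y^p)\,v^*.
\end{align*}
We claim that $\Theta(y,v)$ is integral if $y$ and $v$ are. Indeed $y^*\equiv y^p$ modulo $p$, so the scalar factor of the term of index $\alpha$ is divisible by $p^{\min(|\alpha|,p-1)}$. The denominator of the remaining factor divides $p^{\min(|\alpha|,\dim g)}$.

We now argue by induction. Suppose that $t$ and $w$ are integral modulo $T^n$, with $n\ge1$. Let $\tilde t$ and $\tilde w$ be their truncations in degrees less than $n$, and let $t_n$ and $w_n$ be their coefficients of $T^n$. Then
\[
\Lambda\equiv\Pi(\tilde t)^{-1}\tilde w+uT^n\pmod{T^{n+1}},\qquad\text{where } u=w_n+N(0)(t_n)\Lambda(0)\in F^{-1}E_K.
\]
If $n=1$, then $u$ is integral by assumption. If $n\ge2$, substitute this congruence in $J(0)\Lambda^*=\Lambda$ and multiply by $\Pi(\tilde t)$. This gives
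\[
\Theta(\tilde t,\tilde w)-\tilde w\equiv(u-p^n\varphi u)\,T^n\pmod{T^{n+1}}.
\]
So $u-p^n\varphi u$ is integral. Since $u\in F^{-1}$, we have $\|p^n\varphi u\|\le p^{1-n}\|u\|$. Hence $u$ is integral in this case too.

Modulo $F^0$ we have $u=\kappa_{\Lambda(0)}(t_n)$. Therefore $t_n$ is integral, and then so is $w_n$.
\end{proof}

\subsection{Construction of the arc}

We return to Setting \ref{setting}, and enlarge $B$ so that $\kappa_\lambda$ is injective at every closed point of $\operatorname{Spec}B$.

\begin{proposition}\label{pure}
Assume that $\varphi\lambda=\lambda$, and let $e\in Q_K$ be non-zero with $\varphi e=p^{-1}e$. Then $e\notin F^0$. After multiplying $e$ by a power of $p$, there is an integral arc $\iota$ which satisfies Definition \ref{arc}\textup{(a)} with direction $e$.

Moreover, for every $\zeta$ the vector $\lambda_\zeta=\Pi(x_\zeta)\lambda$ lies in $F^0\E_{x_\zeta,\C}$, and $\kappa_{\lambda_\zeta}$ is injective. In particular, $\iota$ is special if all the $\lambda_\zeta$ are rational.
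\end{proposition}

\begin{proof}
The first claim holds because $\varphi$ maps integral vectors of $F^0$ to integral vectors.

The semisimple algebra $\fh$ is the annihilator of the monodromy invariants in the cohomology of finitely many fibre powers of $g$. By the global invariant cycle theorem, these invariants form the image of the cohomology of smooth compactifications of the total spaces. We spread these out over $B$. Then $\fh_K$ is stable under $\varphi$, and $\fh_K\to Q_K$ is a surjection of isocrystals.

By the Dieudonn\'e--Manin theorem, there is $\xi\in\fh_K$ with
\[
\xi\lambda=e,\qquad\varphi\xi\varphi^{-1}=p^{-1}\xi.
\]
It lowers slopes, so it is nilpotent. Rescale $e$ and $\xi$ so that $\xi$ is integral, and put $\Lambda(\tau)=\exp(\tau\xi)\lambda$.

The scheme $\Xi=\{F\in\check D:\lambda\in F^0\}$ is smooth of codimension $r$ at $F_s^\bullet$. Indeed, its tangent space is the kernel of $\fh_\C/F^0\to Q_\C/F^0$. By strictness this kernel is tangent to the orbit of the stabilizer of $\lambda$, and that orbit lies in $\Xi$.

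Since $\kappa_\lambda$ is bijective, the implicit function theorem gives a unique $\iota\in(TK[[T]])^r$ such that
\begin{equation}\label{implicit}
\exp(-\xi\log z)\,\Psi(\iota(T))\in\Xi.
\end{equation}
Equivalently, $w=\Pi(\iota)\Lambda(\log z)$ lies in $F^0$. The series $\Lambda(\log z)$ satisfies the hypotheses of Lemma \ref{integral}, because $\log(z^p)=p\log z$. So $\iota$ and $w$ are integral.

At $z=\zeta$ we have $\log z=0$, hence $\lambda_\zeta=w(\zeta-1)\in F^0$. This vector lies in $\E_{x_\zeta,\C}$ by Lemma \ref{rational}(i). Finally, $\kappa_{\lambda_\zeta}$ is integral and congruent to $\kappa_\lambda$ modulo the maximal ideal, so it is injective.
\end{proof}

\subsection{Vectors of slope $-1$}

Fix a prime $\ell$ and a homomorphism from $B$ to a number field $k$. Almost every prime $v$ of $k$ of degree one defines an $\mathbb F_p$-point $b$ of $\operatorname{Spec}B$.

Call a Hodge substructure $Q'\subset Q$ \emph{compatible} if, for $B$ and $k$ large enough, the following hold.
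\begin{itemize}
\item $Q'\otimes\Q_\ell$ specializes to a subrepresentation of $\Gal(\overline k/k)$, whose Hodge--Tate numbers are the Hodge numbers of $Q'$.
\item For almost all such $v$, the de Rham realization of $Q'$ is stable under the crystalline Frobenius at $b$. The trace of this Frobenius is rational, and equals the trace of $\mathrm{Frob}_v$ on $Q'\otimes\Q_\ell$.
\end{itemize}

\begin{lemma}\label{slope}
Let $Q'_1,\dots,Q'_m\subset Q$ be compatible, with $\delta(Q'_i)>0$. Then $b$ can be chosen so that each $Q'_{i,K}$ contains a non-zero vector $e$ with $\varphi e=p^{-1}e$.
\end{lemma}

\begin{proof}
Let $a_i$ be the Frobenius trace on $Q'_i$. By the Weil conjectures, $a_i\in\Z[1/p]$ and $|a_i|\le\dim Q$. All slopes are at least $-1$, since $Q_\C=F^{-1}Q_\C$. If the slope $-1$ does not occur in $Q'_i$, then $a_i$ is an integer, so it belongs to a fixed finite set.

Enlarge $k$ so that the Zariski closure of the $\ell$-adic image is connected. The trace on $Q'_i$ is a non-constant function on this group. Otherwise the representation would be unipotent and its Hodge--Tate weights would vanish, contradicting $\delta(Q'_i)>0$.

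So all the traces avoid the finite set on a non-empty open subset of the image which is stable under conjugation. Chebotarev's theorem provides $v$, and the Dieudonn\'e--Manin theorem provides the vectors.
\end{proof}

\section{Density of the typical Hodge locus}\label{s6}

It remains to show that the vectors $\lambda_\zeta$ are rational. We use the following theorem of Berthelot and Ogus.

\begin{theorem}[{\cite[Thm.~3.8]{BO}}]\label{bo}
Let $L/K$ be finite, and let $\mathcal X$ be smooth and projective over $\OO_L$. If the crystalline Chern class of a line bundle on the special fibre lies in $F^1H^2_{\mathrm{dR}}(\mathcal X_L)$, then some power of this bundle lifts to $\mathcal X$.
\end{theorem}

\subsection{Green families}

Let $\E$ be as in Definition \ref{green}. Surjectivity of $u\mapsto\overline\nabla_u\lambda$ is an open condition, so it holds for some real $\lambda$. Near such a class, parallel transport from the bundle of real $(0,0)$-classes to $\E_{s,\R}$ is a submersion \cite[\S1]{Vo}. Hence every dense open subset of $S$ carries a rational transverse class $\lambda$. For such a class, $Q=\lambda^\perp$ and $r=\dim\E_s^{-1,1}$.

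We pass to Setting \ref{setting}. The same argument allows us to shrink $S$ again, at the cost of moving $(s,\lambda)$.

\begin{proposition}\label{nl}
In this situation there is a good point.
\end{proposition}

\begin{proof}
\emph{Step 1: shrinking $S$.} Suppose that $r\ge2$. Then $\E$ has rank at least $5$, so $\fh=\mathfrak{so}(\E_s)$ is simple. We may assume that the period map of $\E$ is immersive.

By the geometric Zilber--Pink theorem (\cite{BKU,BU}; see \cite[Thm.~5.11]{Kh}), the maximal monodromically atypical weakly special subvarieties come from finitely many pairs formed by a subdatum and a normal subgroup of it. As $\fh$ is simple, those of positive dimension lie in finitely many strict special subvarieties. We remove the latter. Every irreducible subvariety $\Sigma$ of positive dimension, with monodromy algebra $\fh_\Sigma$, then satisfies
\begin{equation}\label{gzp}
\delta(\fh/\fh_\Sigma)\le r-\dim\Sigma.
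\end{equation}

\emph{Step 2: the arc.} The class $\lambda$ is a divisor class, so $\varphi\lambda=\lambda$. The structure $Q$ is the orthogonal complement of $H^2(Y)(1)\oplus\Q\lambda$ in $H^2(X_s)(1)$, so it is compatible by \cite{KM}. Lemma \ref{slope} and Proposition \ref{pure} give an arc $\iota$. By Theorem \ref{bo}, each $\lambda_\zeta$ is a rational divisor class. Thus $\iota$ is special.

\emph{Step 3: the arc is Zariski-dense.} This is clear if $r=1$. Let $r\ge2$ and $\fm=\mathfrak{so}(Q)$, and consider the exact sequence
\[
0\to\fm/\fm\cap\fh_\iota\to\fh/\fh_\iota\to Q/Q_\iota\to0.
\]
By \eqref{gzp} and Lemma \ref{closure}, we have $\delta(\fh/\fh_\iota)\le r-\delta(Q_\iota)=\delta(Q/Q_\iota)$. Hence $\delta(\fm/\fm\cap\fh_\iota)=0$.

In particular $\fh_{\iota,\C}$ contains $\fm^{-2,2}=\bigwedge^2Q^{-1,1}$. These operators kill $\lambda$, so they preserve $Q_{\iota,\C}$. By Lemma \ref{closure} there is a non-zero $v\in Q_\iota^{-1,1}$. For any $v'\in Q^{-1,1}$, the vector
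\[
(v\wedge v')\bar v=\langle v,\bar v\rangle v'-\langle v',\bar v\rangle v
\]
lies in $Q_{\iota,\C}$, and $\langle v,\bar v\rangle\neq0$. So $v'\in Q_{\iota,\C}$ and $\delta(Q_\iota)=r$. By Lemma \ref{closure} the arc is Zariski-dense, and Theorem \ref{special} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{picard}]
Take for $\V$ the $H^2$ of the family, and let $x$ be a good point. Then $\E_x$ contains a non-zero Hodge class.

Suppose that it contains two independent ones, $\lambda_1$ and $\lambda_2$. They are algebraic, hence killed by $\fg_x$. The morphism
\[
\fh_x/\fh_x\cap\fg_x\to\E_x\oplus\E_x,\qquad\eta\mapsto(\eta\lambda_1,\eta\lambda_2),
\]
is onto in type $(-1,1)$, because $\mathfrak{so}(\E_x)^{-1,1}=\Hom(\E_x^{0,0},\E_x^{-1,1})$. So $\cm(x)\ge2r$, a contradiction. Hence $\rho(X_x)=\rho(Y)+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cy}]
For $n$ large, Voisin \cite[Prop.~2]{Vo} proves that the general surface of $|nL|$ carries a class of type $(1,1)$ for which the map of Definition \ref{green} is onto. The monodromy of the vanishing cohomology is therefore infinite. By \cite[4.4.1]{De}, its algebraic monodromy group is then the special orthogonal group. So the smooth members of $|nL|$ form a Green family.
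\end{proof}

\subsection{Classes of abelian type}

\begin{proposition}\label{abelian}
In Setting \ref{setting}, if $\E$ is pure of weight $0$ and of abelian type, there is a good point.
\end{proposition}

\begin{proof}
Take for $g$ a disjoint union of fibre powers of an abelian scheme $A\to S$. The idea is to trade $\lambda$ for a divisor class over a larger base.

\emph{Step 1: an auxiliary family.} Let $\M$ be the connected stabilizer of $\lambda$ in the generic Mumford--Tate group of $A$. Let $S'$ be a connected Shimura variety of neat level for $\M$, with abelian scheme $A'$ and a point $s'$ such that $A'_{s'}=A_s$. The class $\lambda$ extends to a flat family $\lambda'$ of Hodge classes over $S'$. The period map $\Psi'$ of $A'$ identifies the germ of $S'$ at $s'$ with the germ of $\M(\C)F_s^\bullet$, which contains the germ of $\Xi$.

Over $S\times S'$, consider $\Hom(H^1(A'),H^1(A))\subset H^2(A'^\vee\times A)(1)$. At $(s,s')$ it contains the divisor class $u=\mathrm{id}$. Up to sign,
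\[
\kappa_u(a,a')=d\Psi(a)-d\Psi'(a').
\]
If this vanishes, then $\kappa_\lambda(a)=0$, so $a=0$ and $a'=0$. Thus $\kappa_u$ is injective. We enlarge $B$ so that these objects are defined over it and $\kappa_u$ stays injective at every closed point.

\emph{Step 2: the arc.} Hodge classes on powers of $A_s$ spread out to horizontal classes over $\operatorname{Spec}B$. They are compatible with $p$-adic comparison and fixed by crystalline Frobenius \cite{Bl}.

By \cite[Thm.~1.2]{KZ}, at a good prime of a large enough number field, the Frobenius conjugacy class in the Mumford--Tate group of an abelian variety is defined over $\Q$ and independent of $\ell$, including $\ell=p$. Hence all the $Q_i$ are compatible.

By Lemmas \ref{slope} and \ref{general}, we can choose $b$ and a general $e$ with $\varphi e=p^{-1}e$. Let $\iota$ and $\xi$ be as in Proposition \ref{pure} and its proof.

\emph{Step 3: rationality.} By \eqref{implicit}, there is a formal arc $\iota'$ in $S'$, defined over $K$, such that
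\[
\Psi'(\iota')=\exp(-\xi\log z)\,\Psi(\iota).
\]
In other words, the parallel transport of $\exp(\xi\log z)\circ u$ along $(\iota,\iota')$ lies in $F^0$. By Lemma \ref{integral}, $\iota'$ is integral.

Put $x'_\zeta=\iota'(\zeta-1)$. The parallel transport of $u$ to $(x_\zeta,x'_\zeta)$ is $\Pi(x_\zeta)\Pi'(x'_\zeta)^{-1}$, and it lies in $F^0$. By Theorem \ref{bo} it is a rational divisor class, hence an isomorphism of rational Hodge structures. It carries the Hodge class $\lambda'_{x'_\zeta}=\Pi'(x'_\zeta)\lambda$ to $\lambda_\zeta$.

So $\lambda_\zeta$ is rational, and $\iota$ is a special arc with general direction.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{main}]
By Sect.~\ref{s2}, it suffices to produce a good point.

In case (1), apply Lemma \ref{kinds} to $\V$. A class of kind (P) would give a transverse special subvariety for $\gr(\V)$. So the class is of kind (N), and Proposition \ref{normal} applies.

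In case (2), apply Lemma \ref{kinds} to the given variation of abelian type, and use Proposition \ref{abelian}. Case (3) is Proposition \ref{nl}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conditional}]
Let $\V$ be geometric, and let $\W\in\langle\V\rangle$ have non-empty transverse Hodge locus. Apply Lemma \ref{kinds} to $\W$ and pass to Setting \ref{setting}. In case (N), Proposition \ref{normal} gives a good point.

In case (P), the Hodge conjecture makes $\lambda$ and the projectors onto the $Q_i$ algebraic. So $\varphi\lambda=\lambda$, and the $Q_i$ are compatible by \cite{KM}. Lemmas \ref{slope} and \ref{general} and Proposition \ref{pure} give an arc with general direction.

Each $\lambda_\zeta$ lies in $F^0$ and is the crystalline class of a cycle on the special fibre. By the $p$-adic variational Hodge conjecture it is algebraic, hence rational. So the arc is special, and again there is a good point $x$. Taking $\W=\V$ proves (i).

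For (ii), $\V$ is the cohomology of a smooth projective family, so the Hodge conjecture gives $\fg_x=\fp_x$. Hence
\[
c_\W(x)\le c_\V(x)=\cm(x)\le r.
\]
Since $\E\in\langle\W\rangle$, the point $x$ lies on a subvariety of the original base which is special for $\W$ and has codimension at least $r$. This subvariety is typical for $\W$.
\end{proof}

\section{The euclidean closure of the transverse Hodge locus}\label{s7}

\begin{proof}[Proof of Proposition \ref{euclid}]
We pass to a finite \'etale cover as in Sect.~\ref{s2}, but do not shrink $S$. Let $\mathcal U\subset\OO(S)^\times$ be the group of units whose Kummer variation belongs to $\langle\V\rangle$.

Let $f\in\mathcal U$ be non-constant. Outside a strict Zariski-closed subset, every point where $f$ is a root of unity carries a transverse class, and so lies in $\HL_\trans$. Since $f$ is an open map, the closure of $\HL_\trans$ contains $\{|f|=1\}$.

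Assume that $\HL_\trans$ is neither empty nor dense, and let $Z$ be transverse for $(\M,D_\M)$. By \cite[Cor.~8.3, Thm.~8.6, Lem.~9.3]{Kh}, $\fm$ and $\fp$ have the same graded pieces in weights $0$ and $-1$, since otherwise $\HL_\trans$ would be dense. By \cite[Prop.~7.9]{Kh}, $\fp/\fm$ then has type $(-1,-1)$.

The construction in the proof of Lemma \ref{kinds} now gives a unit $f\in\mathcal U$ which is a root of unity on $Z$ but not on $S$. So $\HL_\trans$ has the same closure as the union of the sets $\{|f|=1\}$, over the non-constant $f\in\mathcal U$.

If the functions $\log|f|$, for $f\in\mathcal U$, span a real line, this union is a single hypersurface. Otherwise, choose $f,g\in\mathcal U$ with $\log|f|$ and $\log|g|$ linearly independent. Their ratio is real-analytic where it is defined and nowhere locally constant, so it is rational on a dense set. At each point of that set, $|f^ag^b|=1$ for some $(a,b)\neq(0,0)$. The unit $f^ag^b$ is non-constant, by linear independence. So $\HL_\trans$ is dense, contrary to our assumption.

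Finally, take $S=\Gm$, and let $\V$ be the extension of $\Z(0)$ by $\Z(1)^2$ with period map $x\mapsto(x,\alpha)$, where $\alpha=(3+4i)/5$. Since $\alpha$ is not a root of unity, $\pp=\mathbb G_a^2\rtimes\Gm$ and $h^{-1,-1}_{\Lie(\pp)}=2$. The Hodge locus consists of the points where some $x^a\alpha^b$, with $a\neq0$, is a root of unity. All these points are transverse, and all lie on the unit circle.
\end{proof}

\begin{thebibliography}{BBDU}\small

\bibitem[An]{An} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).

\bibitem[BBDU]{BBDU} G.~Baldi, G.~Binyamini, C.~Daw, D.~Urbanik, \emph{On the likelihood of likely intersections}, arXiv:2612.07478.

\bibitem[BKU]{BKU} G.~Baldi, B.~Klingler, E.~Ullmo, \emph{On the distribution of the Hodge locus}, Invent. Math. 235 (2024).

\bibitem[BU]{BU} G.~Baldi, D.~Urbanik, \emph{Effective atypical intersections and applications to orbit closures}, preprint (2024).

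\bibitem[Be]{Be} A.~Beilinson, \emph{On the crystalline period map}, Camb. J. Math. 1 (2013).

\bibitem[BO]{BO} P.~Berthelot, A.~Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. 72 (1983).

\bibitem[Bl]{Bl} D.~Blasius, \emph{A $p$-adic property of Hodge classes on abelian varieties}, in Motives, Proc. Sympos. Pure Math. 55 (1994).

\bibitem[Box]{Box} J.~Boxall, \emph{Sous-vari\'et\'es alg\'ebriques de vari\'et\'es semi-ab\'eliennes sur un corps fini}, in Number Theory (Paris, 1992--1993), Cambridge Univ. Press (1995).

\bibitem[Cha]{Cha} M.~Chardin, \emph{Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France 117 (1989).

\bibitem[Chi]{Chi} K.~C.~T.~Chiu, \emph{Ax--Schanuel for variations of mixed Hodge structures}, Math. Ann.

\bibitem[DN]{DN} F.~D\'eglise, W.~Nizio\l, \emph{On $p$-adic absolute Hodge cohomology and syntomic coefficients I}, Comment. Math. Helv. 93 (2018).

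\bibitem[De]{De} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[DZ]{DZ} R.~Dvornicich, U.~Zannier, \emph{Cyclotomic Diophantine problems (Hilbert irreducibility and invariant sets for polynomial maps)}, Duke Math. J. 139 (2007).

\bibitem[DR]{DR} B.~Dwork, P.~Robba, \emph{Effective $p$-adic bounds for solutions of homogeneous linear differential equations}, Trans. Amer. Math. Soc. 259 (1980).

\bibitem[ES]{ES} S.~Eterovi\'c, T.~Scanlon, \emph{Likely intersections}, arXiv:2211.10592.

\bibitem[Fa]{Fa} G.~Faltings, \emph{Crystalline cohomology and $p$-adic Galois representations}, in Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins Univ. Press (1989).

\bibitem[GK]{GK} Z.~Gao, B.~Klingler, \emph{The Ax--Schanuel conjecture for variations of mixed Hodge structures}, Math. Ann. 388 (2024).

\bibitem[HM]{HM} A.~Huber, S.~M\"uller-Stach, \emph{Periods and Nori Motives}, Springer (2017).

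\bibitem[KM]{KM} N.~Katz, W.~Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).

\bibitem[Kh]{Kh} N.~Khelifa, \emph{On the distribution of mixed Hodge loci}, arXiv:2603.20272.

\bibitem[KU]{KU} N.~Khelifa, D.~Urbanik, \emph{Existence and density of typical Hodge loci}, arXiv:2303.16179.

\bibitem[KZ]{KZ} M.~Kisin, R.~Zhou, \emph{Strongly compatible systems associated to semistable abelian varieties}, arXiv:2505.02165.

\bibitem[Kl]{Kl} B.~Klingler, \emph{Hodge loci and atypical intersections: conjectures}, arXiv:1711.09387.

\bibitem[Kr]{Kr} T.~Kreutz, \emph{$\ell$-Galois special subvarieties and the Mumford--Tate conjecture}, arXiv:2111.01126.

\bibitem[LV]{LV} B.~Lawrence, A.~Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent. Math. 221 (2020).

\bibitem[MP]{MP} D.~Maulik, B.~Poonen, \emph{N\'eron--Severi groups under specialization}, Duke Math. J. 161 (2012).

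\bibitem[Ma]{Ma} B.~Mazur, \emph{Frobenius and the Hodge filtration (estimates)}, Ann. of Math. 98 (1973).

\bibitem[Og]{Og} A.~Ogus, \emph{Hodge cycles and crystalline cohomology}, in Lecture Notes in Math. 900, Springer (1982).

\bibitem[OAI]{OAI} OpenAI, \emph{Effective Zilber--Pink for mixed Shimura varieties}, preprint (December 2026), as cited in arXiv:2612.22702.

\bibitem[Te]{Te} L.~Terenzi, \emph{The exceptional locus of a motivic local system}, arXiv:2603.22171.

\bibitem[Vo]{Vo} C.~Voisin, \emph{On integral Hodge classes on uniruled or Calabi--Yau threefolds}, arXiv:math/0412279.

\bibitem[Vol]{Vol} V.~Vologodsky, \emph{Integrality of instanton numbers}, preprint (2007).

\end{thebibliography}
\end{document}
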